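\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\def\AA{\mathbb A}\def\CC{\mathbb C}\def\QQ{\mathbb Q}\def\RR{\mathbb R}\def\ZZ{\mathbb Z}
\def\Af{\AA_{\rm f}}
\def\fJ{\mathfrak J}\def\fC{\mathfrak C}\def\fo{\mathfrak o}\def\fT{\mathfrak T}
\def\cA{\mathcal A}\def\cH{\mathcal H}\def\cJ{\mathcal J}\def\cK{\mathcal K}
\def\cM{\mathcal M}\def\cS{\mathcal S}\def\cV{\mathcal V}
\def\GL{\mathrm{GL}}\def\SL{\mathrm{SL}}\def\SO{\mathrm{SO}}
\def\diag{\mathrm{diag}}\def\tr{\mathrm{tr}}\def\ord{\mathrm{ord}}
\def\bfe{\mathbf e}\def\bfi{\mathbf i}\def\one{\mathbf 1}
\def\iu{\sqrt{-1}}\def\bsl{\backslash}\def\vph{\varphi}\def\Sig{\Sigma}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{introtheorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
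\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Rigidity and multiplicity one for small cusp forms on $E_7$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We classify the cuspidal representations of the similitude group of type $E_{7,3}$ over $\QQ$ which have, at one prime, a constituent of a Siegel degenerate principal series as local component. They are holomorphic, occur with multiplicity one, are characterized by Maass relations, and correspond bijectively to the elliptic newforms of all weights, levels and characters.
\end{abstract}
\maketitle

\section*{\bf Introduction}

This paper determines all cusp forms on the exceptional group $E_{7,3}$ that look like an Ikeda type lift at a single prime.

We begin with level one. Let $\fJ$ be the exceptional Jordan algebra, $\Omega\subset\fJ(\RR)$ its positive cone, and $\fT=\fJ(\RR)+\iu\,\Omega$ the exceptional tube domain. Baily's modular group $\Gamma$ acts on $\fT$ (see \cite{B}). The Siegel series of $T\in\fJ(\ZZ)\cap\Omega$ at $p$ is
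\[(1-p^{-s})(1-p^{4-s})(1-p^{8-s})f_{p,T}(p^{9-s}),\]
where $f_{p,T}$ is a polynomial of degree $d=\ord_p\det T$ \cite{Ka1}. Put $\tilde f_{p,T}(X)=X^{-d}f_{p,T}(X^2)$. Kim and Yamauchi obtained the following analogue of Ikeda's lifting \cite{I2}.

\begin{introtheorem}[Kim--Yamauchi \cite{KY1}]
Let $h\in S_k(\SL_2(\ZZ))$ be a normalized Hecke eigenform with Satake parameters $\alpha_p^{\pm1}$. Then
\[F_h(Z)=\sum_{T\in\fJ(\ZZ)\cap\Omega}(\det T)^{(k-1)/2}\prod_p\tilde f_{p,T}(\alpha_p)\,e^{2\pi\iu(T,Z)}\]
is a Hecke eigenform in $S_{k+8}(\Gamma)$. Its local component at each prime is a degenerate principal series induced from the Siegel parabolic subgroup.
\end{introtheorem}

In \cite{KY2} they extended the construction to newforms of weight at least $2$ without supercuspidal local components.

To our knowledge, three questions have remained open. Does every newform lift? What is the image of the lifting? Does a lift occur only once in the space of cusp forms?

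For Siegel modular forms, a description of the image by linear relations among Fourier coefficients was conjectured by Kohnen \cite{Ko} and proved by Kohnen and Kojima \cite{KK} and Yamana \cite{Y1}. Multiplicities are governed there by Arthur's classification, which is not available for $E_7$. Kobayashi and Savin \cite{KS} proved multiplicity one for certain small automorphic representations of $E_7$. Those have Fourier coefficients of rank at most two only, so they do not include cusp forms. Locally, Hanzer and Savin \cite{HS} lifted representations of $p$-adic $\SL_2$, including supercuspidal ones, to $E_7$.

We answer the three questions together, with no assumption at the real place.

\begin{introtheorem}[cf. Theorems \ref{thm:11} and \ref{thm:12}]
Let $G$ be the similitude group of type $E_{7,3}$ over $\QQ$.
\begin{enumerate}
\item Every elliptic newform of weight $k\geq1$ lifts to a cuspidal representation of $G(\AA)$ generated by a holomorphic form of weight $k+8$.
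\item If one nonarchimedean component of a cuspidal representation of $G(\AA)$ is a subquotient of a Siegel degenerate principal series, then the representation is the lift of a unique newform.
\item Each lift has multiplicity one in the space of cusp forms, and no other cuspidal representation is nearly equivalent to it.
\end{enumerate}
\end{introtheorem}

In particular, the forms $F_h$ span exactly the space of cusp forms whose Fourier coefficients depend only on the genus of the index.

Here is an outline of the proof. The stabilizer of a nondegenerate index is a group of type $F_4$. Strong approximation for this group turns the hypothesis at one prime into Maass relations at all places. Together with cuspidality, these relations force a lowest weight vector at the real place (\S\ref{sec:3}). In \S\ref{sec:4} we construct the lifts by the method of Ikeda and Yamana \cite{IY} and of \cite{KY2}. The obstacle at a supercuspidal prime is that there is no degenerate principal series to start from. We use no representation at all at the ramified primes: we prescribe a compactly supported function there and extend by weak approximation, as is done in converse theorems \cite{CP}.

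In \S\ref{sec:5} we read off an elliptic cusp form from a Fourier--Jacobi coefficient, as in \cite{KK} and \cite{Y1}, and compare indices of different determinants to show that it controls all the Fourier coefficients. Two representations are then identified by producing a common vector. This last idea comes from Casselman's proof of strong multiplicity one for $\GL_2$ \cite{C}.

\section*{\bf Notation}

Put $\bfe(z)=e^{2\pi\iu z}$, and let $\psi$ be the character of $\AA/\QQ$ with $\psi_\infty=\bfe$. The characteristic function of a set $X$ is written $\one_X$.

Let $\fC$ be the definite octonion algebra over $\QQ$, and $\fo$ the order of integral octonions. It is an even unimodular lattice for the norm form. Let $\fJ$ and $\fJ_2$ be the spaces of hermitian matrices of size $3$ and $2$ over $\fC$, with the integral structures given by $\fo$. We write $(X,T)$ for the trace form and $T^\#$ for the adjoint of $T$. The \emph{corner} of $T\in\fJ$ is its upper left $2\times2$ block. For a ring $R$, the sets $\fJ^\times(R)$ and $\fJ_2^\times(R)$ consist of the elements with determinant in $R^\times$.

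Let $G$ be the similitude group of Freudenthal's $56$-dimensional space, $\nu$ its similitude character, and $C\simeq\GL_1$ its center. The kernel $G^1$ of $\nu$ is Baily's simply connected group, and $\Gamma=G^1(\ZZ)$. The group $G$ splits over every $\QQ_p$. We refer to \cite{B} and \cite{KY1} for its structure.

The Siegel parabolic subgroup is $P=(C\times M)N$. Here $N=\{n(X)\mid X\in\fJ\}$, the group $M$ consists of the $m\in\GL(\fJ)$ with $\det(mX)=\nu(m)\det X$, and $mn(X)m^{-1}=n(mX)$. Define $T[m]$ by $(mX,T)=(X,T[m])$, and put $\psi_T(n(X))=\psi((T,X))$. The stabilizer $M_T$ of an invertible $T$ is of type $F_4$. We use the following facts (see \cite[\S3]{KKY} and \cite[\S4]{KS}):
\begin{enumerate}
\item every element of $\fJ(\QQ)$ can be diagonalized by an element $m\in M(\QQ)$ with $\nu(m)=1$;
\item $M(\QQ)$ and $M(\RR)$ are transitive on the definite elements of $\fJ(\QQ)$ and $\fJ(\RR)$, and $M(\QQ_p)$ is transitive on $\fJ^\times(\QQ_p)$;
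\item every element of $\fJ^\times(\QQ_p)$ is $M(\ZZ_p)$-equivalent to a unique $\diag(p^a,p^b,p^c)$ with $a\leq b\leq c$.
\end{enumerate}

A superscript $+$ on a group means the subgroup where $\nu>0$. The group $G(\RR)^+$ acts on $\fT$, with an automorphy factor $j$ such that $j(zmn,Z)=z$. Put $\bfi=\iu\,1_3$. A holomorphic function $F$ of weight $\kappa$ is identified with the function $\nu(g)^{\kappa/2}j(g,\bfi)^{-\kappa}F(g\bfi)$ on $G(\RR)^+$.

A \emph{cuspidal representation} $\Pi\simeq\otimes_v\Pi_v$ is the space of smooth vectors in an irreducible closed subspace of $L^2_{\rm cusp}(\RR_{>0}G(\QQ)\bsl G(\AA))$, where $\RR_{>0}\subset C(\RR)$. A \emph{cusp form} is a finite sum of such vectors. It is bounded and tends to zero at infinity. For $T\in\fJ(\QQ)$ put
\[\vph_T(g)=\int_{N(\QQ)\bsl N(\AA)}\vph(ng)\overline{\psi_T(n)}\,dn.\]
Then $\vph_T(\gamma g)=\vph_{T[\gamma]}(g)$ for $\gamma\in M(\QQ)$.

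The letter $\Sig$ always denotes a nonempty finite set of primes. Put $\QQ_\Sig=\prod_{p\in\Sig}\QQ_p$ and $\ZZ_\Sig=\prod_{p\in\Sig}\ZZ_p$. We write $\AA=\RR\times\QQ_\Sig\times\AA'$, and accordingly $T=(T_\infty,T_\Sig,T')$. Finally,
\[U=\{T\in\fJ^\times(\ZZ_\Sig)\mid\text{the corner of $T$ lies in }\fJ_2^\times(\ZZ_\Sig)\}.\]

\section{\bf Main Theorem}\label{sec:1}

For quasi-characters $\mu_1,\mu_2$ of $\QQ_p^\times$, the degenerate principal series $I(\mu_1,\mu_2)$ consists of the smooth functions $f$ on $G(\QQ_p)$ with
\[f(zmng)=\mu_1\mu_2(z)\,\mu_1(\nu(m))\,|\nu(m)|^{9/2}f(g).\]

Let $\cA_k$ be the set of unitary cuspidal representations of $\GL_2(\AA)$, with central character trivial on $\RR_{>0}$, attached to holomorphic newforms of weight $k$. If $\sigma\in\cA_k$ is unramified at $p$, then $\sigma_p$ is a principal series $\pi(\mu_1,\mu_2)$, and $\mu_1,\mu_2$ are unitary by the theorems of Deligne and Deligne--Serre. In this case we put $I(\sigma_p)=I(\mu_1,\mu_2)$.

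\begin{theorem}\label{thm:11}
Let $k\geq1$ and $\sigma\in\cA_k$. There is exactly one cuspidal representation $\Pi(\sigma)$ that contains a nonzero holomorphic form of weight $k+8$ and satisfies $\Pi(\sigma)_p\simeq I(\sigma_p)$ for almost all $p$. This isomorphism holds whenever $\sigma_p$ is unramified. If $\sigma\neq\sigma'$, then $\Pi(\sigma)$ and $\Pi(\sigma')$ are not nearly equivalent.
\end{theorem}

\begin{definition}\label{def:11}
A cusp form $\vph$ satisfies the \emph{Maass relations} if
\[\vph_T(hg)=\vph_T(g)\qquad(T\in\fJ^\times(\QQ),\ h\in M_T(\AA),\ g\in G(\AA)).\]
\end{definition}

These conditions are closed and stable under right translation. So if one nonzero vector of a cuspidal representation satisfies them, all do.

We can now state the classification.

\begin{theorem}\label{thm:12}
For a cuspidal representation $\Pi$ of $G(\AA)$ the following are equivalent:
\begin{enumerate}
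\item $\Pi=\Pi(\sigma)$ for some $k\geq1$ and $\sigma\in\cA_k$;
\item for some prime $p$, $\Pi_p$ is a subquotient of some $I(\mu_1,\mu_2)$;
\item for some prime $p$, the twisted Jacquet module $(\Pi_p)_{N,\psi_{1_3}}$ is finite-dimensional;
\item for every prime $p$, this module is one-dimensional;
\item $\Pi$ satisfies the Maass relations.
\end{enumerate}
When they hold, $\Pi_p$ is unramified if and only if $\sigma_p$ is.
\end{theorem}

The next two corollaries follow at once.

\begin{corollary}\label{cor:11}
A cuspidal representation nearly equivalent to $\Pi(\sigma)$ is equal to $\Pi(\sigma)$. In particular, $\Pi(\sigma)$ has multiplicity one in the space of cusp forms.
\end{corollary}

\begin{corollary}\label{cor:12}
If an unramified subquotient of a degenerate principal series is a local component of a cuspidal representation, then it is induced from a unitary character of $P(\QQ_p)$.
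\end{corollary}

In level one the theorem takes a classical form. Let $\epsilon(T)$ be the largest integer dividing $T$ in $\fJ(\ZZ)$.

\begin{corollary}\label{cor:13}
A form $F(Z)=\sum_Ta(T)\bfe((T,Z))$ in $S_\kappa(\Gamma)$ is a linear combination of the lifts $F_h$ if and only if $a(T)$ depends only on $\epsilon(T)$, $\epsilon(T^\#)$ and $\det T$.
\end{corollary}

\begin{remark}
At a ramified prime it is natural to compare $\Pi(\sigma)_p$ with the local lifts of \cite{HS}. We do not make this comparison, and the proofs do not need it.
\end{remark}

\section{\bf Jacobi forms and degenerate principal series}\label{sec:2}

Let $H\simeq\SL_2$ be the subgroup of $G$ attached to the $(3,3)$ entry, so that its upper unipotent elements are the $n(\diag(0,0,b))$. Let $w\in H(\ZZ)$ be the Weyl element. The element $d(a)=\diag(a,a^{-1})$ of $H$ equals $a^{-1}m_a$, where $m_aX=\diag(1,1,a)X\diag(1,1,a)$.

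For $x\in\fC^2$ there is a unipotent element $u(x)\in M$ such that
\[S_{x,t}:=(S\oplus t)[u(x)]=\begin{pmatrix}S&Sx\\{}^t\bar xS&t+S[x]\end{pmatrix},\qquad\det S_{x,t}=t\det S.\]
If $S$ is invertible, each element with corner $S$ is $S_{x,t}$ for a unique pair $(x,t)$. The $u(x)$ and the $n(X)$ with $X_{33}=0$ generate the unipotent radical $V$ of a maximal parabolic subgroup $Q$ of type $D_5\times A_1$. The center of $V$ is $V_0=n(\fJ_2)$, and $\cJ=V\rtimes H$ is the Jacobi group. We write $\psi_S$ for the restriction of $\psi_{S\oplus0}$ to $V_0$.

For invertible $S$, the Weil representation $\omega_S$ of $\cJ$ acts on Schwartz functions on $\fC^2$, locally or adelically. The element $u(x)$ acts by translation, $w$ acts by the Fourier transform for the quadratic form $S[x]$, and
\[\omega_S(n(X))\phi(x)=\psi((S_{x,0},X))\phi(x),\qquad\omega_S(d(a))\phi(x)=|a|^8\phi(ax).\]
If $S\in\fJ_2^\times(\ZZ_p)$, then $H(\ZZ_p)$ fixes $\one_{\fo_p^2}$.

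We first recall the theta decomposition (cf. \cite{I1}, \cite{KY1}). Let $S\in\fJ_2(\QQ)$ be positive definite. A \emph{Jacobi form} of weight $\kappa$ and index $S$ is a smooth function $\Phi$ of moderate growth on $\cJ(\QQ)\bsl\cJ(\AA)$ with three properties: it transforms by $\psi_S$ under $V_0(\AA)$, it has weight $\kappa$ under $\SO(2)\subset H(\RR)$, and it is killed by the elements of negative $\SO(2)$-weight in the complexified Lie algebra of $\cJ$. These are the classical holomorphic Jacobi forms of all levels.

Let $\cM_k$ and $\cS_k$ be the spaces of holomorphic modular forms and cusp forms of weight $k$ for all congruence subgroups, viewed as functions on $H(\QQ)\bsl H(\AA)$. Let $c_h(t)$ be the $t$-th Fourier coefficient of $h\in\cM_k$. Write $\omega_{S,\rm f}$ for the finite adelic Weil representation. For $\phi\in\omega_{S,\rm f}$ put
\[\Theta_\phi(y)=\sum_{x\in\fC^2}\omega_S(y)(\phi_\infty\otimes\phi)(x),\qquad\phi_\infty(x)=e^{-2\pi S[x]}.\]
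Then $\phi\otimes h\mapsto\Theta_\phi h$ is a $\cJ(\Af)$-isomorphism from $\omega_{S,\rm f}\otimes\cM_{\kappa-8}$ onto the space of Jacobi forms. For $\Phi=\sum_i\Theta_{\phi_i}h_i$ we get
\begin{align}
\Phi_{S_{x,t}}(1)&=e^{-2\pi(t+S[x])}\sum_i\phi_i(x)c_{h_i}(t),\label{tag:21}\\
\Phi_{S\oplus t}(d(a)u(x))&=a^\kappa e^{-2\pi(a^2t+S[x]-t)}\Phi_{S\oplus t}(1).\label{tag:22}
\end{align}
In \eqref{tag:22}, $a>0$ and $x$ are taken at the real place. The case $t=0$ shows that bounded Jacobi forms lie in $\omega_{S,\rm f}\otimes\cS_{\kappa-8}$.

Next we recall the results we need on $I(\mu_1,\mu_2)$. They are due to Karel and Weissman (\cite{Ka1}, \cite{Ka2}, \cite{W}), except for the bound, which is from \cite{KY1}. They are collected in \cite[\S5]{KY2}. Let $\iota=\iota_2w$ be the Weyl element acting by $Z\mapsto-Z^{-1}$, where $\iota_2$ is the product of the Weyl elements attached to the $(1,1)$ and $(2,2)$ entries.

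\begin{theorem}\label{thm:21}
Let $T\in\fJ^\times(\QQ_p)$.
\begin{enumerate}
\item For all $\mu_1,\mu_2$, the $(N,\psi_T)$-equivariant functionals on $I(\mu_1,\mu_2)$ form a line. It is spanned by the analytic continuation of
\[\Lambda_T(f)=\int_{\fJ(\QQ_p)}f(\iota n(X))\psi(-(T,X))\,dX.\]
\item Let $\mu_1,\mu_2$ be unramified and unitary, and put $\rho=\mu_1\mu_2^{-1}(p)$. Then $I(\mu_1,\mu_2)$ is irreducible. For its normalized spherical vector $f^\circ$ and integral $T$,
\[\Lambda_T(f^\circ)=c_pf_{p,T}(\rho),\qquad c_p=(1-p^{-1}\rho)(1-p^{-5}\rho)(1-p^{-9}\rho).\]
The polynomial $f_{p,T}$ is monic of degree $d=\ord_p\det T$, and its coefficients are at most $p^{11d}$ in absolute value.
\end{enumerate}
\end{theorem}

For the rest of this section let $\sigma_p=\pi(\mu_1,\mu_2)$ with $\mu_1,\mu_2$ unramified and unitary. For $f\in I(\sigma_p)$ put
\[W_T^f(g)=c_p^{-1}\mu_2(\det T)|\det T|^{9/2}\Lambda_T(gf).\]
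A change of variables gives $W_T^f(mg)=W^f_{T[m]}(g)$. We write $W_{T,p}$ for $W_T^{f^\circ}$ and put $B_{\sigma,p}(T)=W_{T,p}(1)$. The function $B_{\sigma,p}$ is $M(\ZZ_p)$-invariant and supported on integral elements, and $B_{\sigma,p}(1_3)=1$.

The next lemma is a form of the local Fourier--Jacobi computation of \cite{I1}, \cite{W} and \cite{KY2}. We realize $\sigma_p$ in its Kirillov model, on functions $\eta(t)$ of $t\in\QQ_p^\times$.

\begin{lemma}\label{lem:21}
For $S\in\fJ_2^\times(\QQ_p)$ there is a $\cJ(\QQ_p)$-isomorphism $I(\sigma_p)_{V_0,\psi_S}\simeq\omega_S\otimes\sigma_p$ with the following property. If $f$ has image $\sum_i\phi_i\otimes\eta_i$, then
\begin{equation}
W^f_{S_{x,t}}(1)=|t|^4\sum_i\phi_i(x)\eta_i(t).\label{tag:23}
\end{equation}
\end{lemma}

\begin{proof}
Under the Levi subgroup of $Q$, the $56$-dimensional space has the grading
\[(1\otimes2)\oplus16\oplus(10\otimes2)\oplus16'\oplus(1\otimes2).\]
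The Lie algebra of $V_0$ is the quadratic space $10$, and it raises the degree by two. The variety $P\bsl G$ of highest weight lines has five $Q$-orbits, represented by weight lines in the five pieces.

In each piece but the lowest, a weight vector is fixed by a maximal totally isotropic subspace of $V_0$. Indeed, it is fixed by the annihilator of a pure spinor, by the orthogonal complement of an isotropic vector, or by all of $V_0$. Since $\det S\neq0$, the character $\psi_S$ is nontrivial on every maximal totally isotropic subspace. Hence only the open orbit $P\iota_2Q=P\iota_2\cJ$ contributes to the $(V_0,\psi_S)$-coinvariants.

For $f$ supported on this orbit put
\[\beta_f(y)=\int_{V_0}f(\iota_2zy)\overline{\psi_S(z)}\,dz\qquad(y\in\cJ(\QQ_p)).\]
The stabilizer of $P\iota_2$ in $\cJ$ is generated by $D=\{d(a)\}$ and the $n(X)$ with zero corner. So $f\mapsto\beta_f$ identifies the coinvariants with the representation of $\cJ(\QQ_p)$ compactly induced, without normalization, from the character $\psi_{S\oplus0}\otimes\mu_1\mu_2^{-1}|\cdot|^9$ of $ND$. By induction in stages this is $\omega_S\otimes\pi(\mu_1,\mu_2)$. Explicitly, a tensor $\phi\otimes\xi$ corresponds to the function $vh\mapsto(\omega_S(vh)\phi)(0)\,\xi(h)$.

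It suffices to prove \eqref{tag:23} for $x=0$. Both sides are then $(N,\psi_{S\oplus t})$-equivariant in $f$, so by Theorem \ref{thm:21} (1) we may assume that $f$ is supported on $P\iota N$. Let $\beta_f$ correspond to $\sum_i\phi_i\otimes\xi_i$, and write $n_b=n(\diag(0,0,b))$. Conjugation by $w$ carries the $(1,3)$ and $(2,3)$ entries of $N$ to the $u(x)$. Therefore
\begin{align*}
\Lambda_{S\oplus t}(f)&=\iint\beta_f(u(x)wn_b)\psi(-tb)\,dx\,db\\
&=c\sum_i\phi_i(0)\int\xi_i(wn_b)\psi(-tb)\,db,
\end{align*}
where $c\neq0$ depends only on $S$. The last integral is $\mu_2(t)^{-1}|t|^{-1/2}\eta_i(t)$, where $\eta_i$ is the Kirillov function of $\xi_i$. Rescaling the isomorphism gives \eqref{tag:23}.
\end{proof}

For $S=1_2$ the image of $f^\circ$ is fixed by $\cJ(\ZZ_p)$, so it is $\one_{\fo_p^2}$ tensored with a spherical vector. It follows that
\begin{equation}
B_{\sigma,p}(\diag(1,1,p^e))=p^{-9e/2}\sum_{i=0}^e\mu_1(p)^i\mu_2(p)^{e-i}.\label{tag:24}
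\end{equation}

\section{\bf Fourier coefficients of cusp forms}\label{sec:3}

\begin{lemma}\label{lem:31}
A cusp form that vanishes on $N(\AA)M(\AA)$ is zero.
\end{lemma}

\begin{proof}
Let $\vph$ be such a form, fixed by a compact open subgroup $K$ of $G(\Af)$. Strong approximation for $G^1$ gives $G(\AA)=G(\QQ)G(\RR)^+M(\Af)K$. For $m\in M(\Af)$, the function $g\mapsto\vph(gm)$ lives on an arithmetic quotient of $G^1(\RR)$ and vanishes on the identity component of $P(\RR)\cap G^1(\RR)$. This group has dense image in the quotient, since the expanding translates of a compact $N(\RR)$-orbit become equidistributed.
\end{proof}

For a place $v$ and $\phi\in C_c^\infty(\fJ(\QQ_v))$, write $\phi(T)=\int\check\phi(X)\psi((T,X))\,dX$ and put
\[(\phi*\vph)(g)=\int_{\fJ(\QQ_v)}\check\phi(X)\vph(gn(X))\,dX.\]
This operator preserves each cuspidal representation $\Pi$ and acts through the factor $\Pi_v$. We also use it with $\QQ_\Sig$ in place of $\QQ_v$. We have
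\begin{equation}
(\phi*\vph)_T(m)=\phi(T[m_v])\,\vph_T(m)\qquad(m\in M(\AA)).\label{tag:31}
\end{equation}
If $v$ is finite, it acts on $(\Pi_v)_{N,\psi_T}$ by the scalar $\phi(T)$.

The following lemma is the analogue of a theorem of Li \cite{L}. Its local-global step is Howe's \cite{H}.

\begin{lemma}\label{lem:32}
Every cuspidal representation $\Pi$ has a nonzero Fourier coefficient of rank three. In particular, $(\Pi_p)_{N,\psi_{1_3}}\neq0$ for every $p$.
\end{lemma}

\begin{proof}
Let $r$ be the largest rank of an index $T$ such that $\vph_T(1)\neq0$ for some $\vph\in\Pi$. By cuspidality $r>0$. Suppose that $r\leq2$. We may assume that $T$ is diagonal and that its upper left $r\times r$ block $S$ is invertible.

Fix a prime $p$. If $T_1\in\fJ(\QQ_p)$ has rank greater than $r$, then $(\Pi_p)_{N,\psi_{T_1}}=0$. Otherwise $\phi*\vph'\neq0$ for some $\vph'\in\Pi$ and some $\phi$ supported on elements of rank greater than $r$, which contradicts \eqref{tag:31} and Lemma \ref{lem:31}.

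Let $V_r$ be $V$ if $r=2$. If $r=1$, let it be the Heisenberg subgroup of $V$ generated by the $u({}^t(x_1,0))$ and the $(1,3)$ entries of $N$. It is normalized by $H$. By the Stone--von Neumann theorem, the coinvariants of $\Pi_p$ for the center of $V_r$ and the character $\psi_T$ have the form $\omega\otimes E$. Here $\omega$ is the Weil representation on $\fC(\QQ_p)^r$ attached to $S$, and $E$ is a smooth $H(\QQ_p)$-module.

A nonzero Whittaker functional on $E$ would give a nonzero $(\Pi_p)_{N,\psi_{T_1}}$ with $T_1$ having a nonzero principal minor of size $r+1$. So there is none, and $H(\QQ_p)$ acts trivially on $E$. The functional $\vph\mapsto\vph_T(1)$ factors through evaluation at $0$ in $\omega$. Hence
\[|\vph_T(d(a))|=|a|_p^{4r}\,|\vph_T(1)|\qquad(a\in\QQ_p^\times).\]
This is impossible, since $\vph$ is bounded.
\end{proof}

\begin{proposition}\label{prop:31}
If $(\Pi_p)_{N,\psi_{1_3}}$ is finite-dimensional for one prime $p$, then $\Pi$ satisfies the Maass relations.
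\end{proposition}

\begin{proof}
Let $T\in\fJ^\times(\QQ)$. The space $(\Pi_p)_{N,\psi_T}$ is finite-dimensional, because $T$ is $M(\QQ_p)$-equivalent to $1_3$. The group $M_T(\QQ_p)$ acts on it with open kernel. This group is split of type $F_4$, hence simple, so it acts trivially.

The function $h\mapsto\vph_T(hg)$ on $M_T(\AA)$ is therefore left invariant under both $M_T(\QQ_p)$ and $M_T(\QQ)$. Their product is dense by strong approximation, so the function is constant.
\end{proof}

The next lemma should be compared with the general results of \cite{GGS} on the largest orbits of cusp forms.

\begin{lemma}\label{lem:33}
If a cusp form $\vph$ satisfies the Maass relations, then $\vph_T=0$ for every indefinite $T\in\fJ^\times(\QQ)$.
\end{lemma}

\begin{proof}
We may assume that $T=S\oplus t$ with $S$ indefinite. Then $M_T$ contains the spin group of the orthogonal complement of $S$ in the quadratic space $(\fJ_2,\det)$. This complement has signature $(1,8)$, so it is isotropic over $\QQ$. Hence there are a rational cocharacter $\lambda$ of $M_T$ and a nonzero $X\in\fJ(\QQ)$ such that $\lambda(a)X=a^eX$ with $e>0$.

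View $X$ in the Lie algebra of the abelian group $N$. For real $a>0$ and all $n\in N(\AA)$, the vector $\mathrm{Ad}(n\lambda(a)g)^{-1}X$ is $\mathrm{Ad}(g)^{-1}X$ with its real component multiplied by $a^{-e}$. So as $a\to\infty$, the points $n\lambda(a)g$ leave every compact subset of $\RR_{>0}G(\QQ)\bsl G(\AA)$, uniformly in $n$. Thus $\vph_T(g)=\vph_T(\lambda(a)g)\to0$.
\end{proof}

If $\vph$ satisfies the Maass relations, we can define its \emph{Kirillov function} on $\{T\in\fJ^\times(\AA)\mid T_\infty\in\pm\Omega\}$ by
\[\cK_\vph(1_3[m])=\vph_{1_3}(m)\qquad(m\in M(\AA)).\]
Then $\vph_T(m)=\cK_\vph(T[m])$ for every definite $T\in\fJ(\QQ)$. By \eqref{tag:31}, the operator $\phi*$ multiplies $\cK_\vph(T)$ by $\phi(T_v)$.

Call $\vph$ \emph{regular} if $\vph_T$ vanishes on $M(\AA)$ whenever $\det T=0$. Holomorphic cusp forms are regular. So is $\phi*\vph$ for any $\vph$, if $\phi$ is supported on invertible elements.

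\begin{lemma}\label{lem:34}
Let $\vph$ be a cusp form satisfying the Maass relations.
\begin{enumerate}
\item If $\vph$ is regular and $\cK_\vph=0$, then $\vph=0$.
\item For each $T_0\in\fJ^\times(\QQ_\Sig)$, the span of the $P(\QQ_\Sig)$-translates of $\vph$ contains a regular form whose Kirillov function is $\one_U(T_\Sig)\,\cK_\vph(T_\infty,T_0,T')$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from Lemmas \ref{lem:31} and \ref{lem:33}.

For (2), note that $\vph$ is fixed by an open subgroup of $M(\QQ_\Sig)$. So $\cK_\vph(T)$ is independent of $T_\Sig$ in a neighborhood $O$ of $T_0$. Partition $U$ into finitely many compact open sets $U_i$ such that $U_i[m_i]\subset O$ for some $m_i\in M(\QQ_\Sig)$. The required form is $\sum_i\one_{U_i}*\vph(\cdot\,m_i)$.
\end{proof}

\begin{proposition}\label{prop:32}
If $\Pi$ satisfies the Maass relations, then $\Pi_\infty$ contains a nonzero vector $\xi$ with the following properties:
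\begin{enumerate}
\item $\xi$ has some weight $\kappa$ under $\SO(2)\subset H(\RR)$;
\item $\xi$ is killed by all elements of negative $\SO(2)$-weight in the complexified Lie algebra of $G$;
\item $\phi*\xi=0$ for all $\phi\in C_c^\infty(-\Omega)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix a prime $p$. By Lemma \ref{lem:32}, the finite part of $\Pi$ has a nonzero vector $\xi_{\rm f}$ in the image of an operator $\phi_p*$ with $\phi_p$ supported in $\fJ^\times(\QQ_p)$. Then $\xi\otimes\xi_{\rm f}$ is regular for every $\xi\in\Pi_\infty$. If $\phi\in C_c^\infty(\fJ(\RR))$ vanishes on $\pm\Omega$, Lemma \ref{lem:34} (1) gives $\phi*\xi=0$. So the spectral measure of $N(\RR)$ on the Hilbert completion $\cH$ of $\Pi_\infty$ is carried by $\overline\Omega\cup-\overline\Omega$.

By Lemma \ref{lem:32}, $\cH$ has no nonzero $G^1(\RR)$-fixed vector. The Howe--Moore theorem then shows that the hyperplane $T_{11}=0$ has spectral measure zero. Hence the spectral subspace $\cH^+$ of $\overline\Omega$ is also that of the half-space $T_{11}>0$.

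The first description shows that $\cH^+$ is stable under $P(\RR)^+$. The second shows that it is stable under $H(\RR)$, which commutes with $n(\diag(b,0,0))$. These two groups generate $G(\RR)^+$. Moreover $\cH^+\neq0$, because $-1\in M(\RR)$ exchanges it with its orthogonal complement.

Since $T_{33}\geq0$ on $\overline\Omega$, the operator $-\iu\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$ is nonnegative on the smooth vectors of $\cH^+$. So is its conjugate by $w$, and so is their sum $-\iu\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. Thus the weights of $\SO(2)$ on $\cH^+$ are nonnegative. Any nonzero smooth vector of least weight in $\cH^+$ has the three properties.
\end{proof}

\section{\bf Construction of the lifts}\label{sec:4}

Let $\sigma\in\cA_k$ be unramified outside $\Sig$. Put $\kappa=k+8$ and $B_\sigma=\prod_{p\notin\Sig}B_{\sigma,p}$. For $T\in\Omega$ and $g\in G(\RR)^+$ put
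\[W_{T,\infty}(g)=(\nu(g)\det T)^{\kappa/2}j(g,\bfi)^{-\kappa}\bfe((T,g\bfi)).\]
Then $W_{T,\infty}(mg)=W_{T[m],\infty}(g)$ for $m\in M(\RR)^+$. On $G(\RR)^+\times G(\AA')$ we define
\begin{equation}
\vph_\sigma(g)=\sum_{T\in\fJ(\QQ)\cap\Omega}\one_U(T)\,W_{T,\infty}(g_\infty)\prod_{p\notin\Sig}W_{T,p}(g_p).\label{tag:41}
\end{equation}
Fix the finite part of $g$. By the Iwasawa decomposition and Theorem \ref{thm:21} (2), the sum runs over a lattice and its coefficients have polynomial growth. So it converges absolutely and defines a holomorphic function on $\fT$.

We say that a property holds for rational elements \emph{near $1$} if it holds for those lying in some neighborhood of $1$ in $G(\QQ_\Sig)$.

\begin{lemma}\label{lem:41}
The function $\vph_\sigma$ is left invariant under the elements of $G(\QQ)^+$ near $1$.
\end{lemma}

\begin{proof}
Invariance under $N(\QQ)$ and $C(\QQ)$ near $1$ holds because $\psi$ and the central character of $\sigma$ are trivial on rational points. The elements of $M(\QQ)^+$ near $1$ preserve $U$, so they permute the terms of \eqref{tag:41}.

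We turn to $H(\QQ)$. Let $S\in\fJ_2(\QQ)$ be positive definite and lie in $\fJ_2^\times(\ZZ_\Sig)$. Let $\vph^S$ be the part of \eqref{tag:41} in which $T$ has corner $S$. As a function on $\fT$, it depends on the corner $Z_1$ of $Z$ only through the factor $\bfe((S,Z_1))$. So its invariance under an element of $H(\QQ)$ can be tested on $\cJ(\RR)\times G(\AA')$.

Fix $g'\in G(\AA')$. We choose a vector in $\omega_S\otimes\sigma_v$ at each place $v$.
\begin{itemize}
\item At $p\notin\Sig$, take the image of $g'_pf^\circ$ in Lemma \ref{lem:21}.
\item At $\infty$, take $(\det S)^{\kappa/2}e^{-2\pi\tr S}\phi_\infty\otimes\eta_\infty$, where $\eta_\infty(t)=t^{k/2}e^{-2\pi t}$ $(t>0)$ is the lowest weight vector. Then \eqref{tag:23} holds for $W_{T,\infty}$ and its right $\cJ(\RR)$-translates.
\item At $\Sig$, take $\one_{\fo_\Sig^2}\otimes\eta_\Sig$ with $\eta_\Sig=\one_{\ZZ_\Sig^\times}$. This is allowed because every Kirillov model contains $C_c^\infty(\QQ_p^\times)$. We have $\one_U(S_{x,t})=\one_{\fo_\Sig^2}(x)\eta_\Sig(t)$.
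\end{itemize}
The tensor product of these vectors gives a Jacobi form $\Phi=\sum_i\Theta_{\phi_i}h_i$, where the $h_i$ are restrictions of forms in $\sigma$. The factors $|t|_v^4$ in \eqref{tag:23} multiply to $1$. Summing over $x$ and $t$, we obtain
\[\vph^S(yg')=\Phi(y)\qquad(y\in\cJ(\RR)\times\cJ(\AA')).\]

The function $\Phi$ is left $H(\QQ)$-invariant. It is right invariant under the stabilizer of $\eta_\Sig$ in $H(\ZZ_\Sig)$, an open subgroup that depends neither on $S$ nor on $g'$. Hence $\vph_\sigma$ is invariant under $H(\QQ)$ near $1$.

Let $\overline N$ be the group opposite to $N$. It is an irreducible representation of $M$, and the lower unipotent subgroup of $H$ is a line in it. The elements of $M(\QQ)^+$ near $1$ are Zariski dense in $M$. So $27$ of them carry this line to linearly independent lines. Every element of $\overline N(\QQ)$ sufficiently near $1$ is a product of rational elements near $1$ of these lines, and therefore fixes $\vph_\sigma$.

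Finally, an element of $G(\QQ)^+$ near $1$ is a product of elements near $1$ of $\overline N(\QQ)$, $C(\QQ)$, $M(\QQ)^+$ and $N(\QQ)$.
\end{proof}

By Lemma \ref{lem:41} and weak approximation, $\vph_\sigma$ extends uniquely to a function on $G(\QQ)\bsl G(\AA)$ that is right invariant under a small open subgroup of $G(\QQ_\Sig)$. It is a holomorphic modular form of weight $\kappa$; the condition at the cusps holds by the Koecher principle. Its Fourier coefficients on $G(\RR)^+\times G(\AA')$ are the terms of \eqref{tag:41}. It is nonzero, since the term $T=1_3$ is nonzero at $g=1$.

Let $\cV$ be the span of the $G(\Af)$-translates of $\vph_\sigma$. For $p\notin\Sig$, formula \eqref{tag:41} shows that $\cV$ is a sum of copies of $I(\sigma_p)$ as a $G(\QQ_p)$-module.

\begin{lemma}\label{lem:42}
The form $\vph_\sigma$ is cuspidal.
\end{lemma}

\begin{proof}
Suppose that an element of $\cV$ has a nonzero coefficient of rank two. We may take its index to be $S\oplus0$ with $S$ positive definite. The Fourier--Jacobi coefficients of index $S$ of the elements of $\cV$ form a module $\omega_{S,\rm f}\otimes E$, where $E\subset\cM_k$ is not contained in $\cS_k$. By Lemma \ref{lem:21}, for each $p\notin\Sig$ the $H(\QQ_p)$-module $E$ is a quotient of a sum of copies of $\sigma_p$.

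Taking constant terms maps $E$ nontrivially to the principal series of $H(\Af)$ attached to $\chi|\cdot|^{k-1}$, for some Dirichlet character $\chi$. Hence
\[\mu_1\mu_2^{-1}=(\chi_p|\cdot|^{k-1})^{\pm1}\qquad(p\notin\Sig).\]
As $\mu_1,\mu_2$ are unitary, $k=1$. But then the partial $L$-function
\[L^\Sig(s,\sigma\times\sigma^\vee)=\zeta^\Sig(s)^2L^\Sig(s,\chi)L^\Sig(s,\chi^{-1})\]
has a pole of order at least two at $s=1$, which contradicts the cuspidality of $\sigma$.

So the Siegel operator sends $\cV$ to forms of weight $\kappa$ on the tube domain over $\fJ_2$ that have only degenerate Fourier coefficients. For such a form, the theta components of a Fourier--Jacobi coefficient of positive index are constant modular forms of weight $\kappa-4>0$, so they vanish. This kills the coefficients at $\diag(s,0,0)$ with $s>0$, and hence all those of rank one. The image of the Siegel operator now consists of constants of weight $\kappa>0$, so it is zero.
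\end{proof}

Thus $\vph_\sigma$ generates a finite sum of cuspidal representations. Each of them contains a nonzero holomorphic form of weight $\kappa$ and has component $I(\sigma_p)$ at every $p\notin\Sig$. By Theorem \ref{thm:21} (1) and Proposition \ref{prop:31}, $\vph_\sigma$ satisfies the Maass relations.

Each $T$ in the domain of the Kirillov function is $T_0[m]$ with $T_0$ rational, $m_\infty\in M(\RR)^+$ and $m_\Sig$ as close to $1$ as we wish. So \eqref{tag:41} gives
\begin{equation}
\cK_{\vph_\sigma}(T)=E_\kappa(T_\infty)\,\one_U(T_\Sig)\,B_\sigma(T'),\label{tag:42}
\end{equation}
where $E_\kappa(Y)=\one_\Omega(Y)(\det Y)^{\kappa/2}e^{-2\pi\tr Y}$.

\begin{proof}[Proof of Theorem \ref{thm:11}]
Let $\Pi$ be any cuspidal representation that contains a nonzero holomorphic form of weight $\kappa$ and has $\Pi_p\simeq I(\sigma_p)$ for $p\notin\Sig$. We have just seen that one exists. It satisfies the Maass relations by Proposition \ref{prop:31}.

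Let $\vph\in\Pi$ be holomorphic of weight $\kappa$ and fixed by $G(\ZZ_p)$ for $p\notin\Sig$. Holomorphy and Theorem \ref{thm:21} (1) give
\begin{equation}
\cK_\vph(T)=E_\kappa(T_\infty)\,\cK_{\vph,\Sig}(T_\Sig)\,B_\sigma(T')\label{tag:43}
\end{equation}
with a locally constant function $\cK_{\vph,\Sig}$. If $\vph\neq0$, then $\cK_{\vph,\Sig}\neq0$ by Lemma \ref{lem:34} (1). By Lemma \ref{lem:34} (2), $\Pi$ contains a regular form with the Kirillov function \eqref{tag:42}. That form is $\vph_\sigma$, by Lemma \ref{lem:34} (1) again.

Hence $\Pi$ is generated by $\vph_\sigma$ and is unique. Enlarging $\Sig$ shows that it does not depend on $\Sig$. Any prime at which $\sigma$ is unramified can be left out of $\Sig$.

If $I(\sigma_p)\simeq I(\sigma'_p)$, then $B_{\sigma,p}=B_{\sigma',p}$ by Theorem \ref{thm:21} (1), so $\sigma_p\simeq\sigma'_p$ by \eqref{tag:24}. The last assertion now follows from strong multiplicity one for $\GL_2$.
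\end{proof}

\section{\bf Proof of Main Theorem}\label{sec:5}

\begin{definition}\label{def:51}
Let $B$ be a function on $\fJ^\times(\AA')$ that is invariant under $\prod_{p\notin\Sig}M(\ZZ_p)$ and supported on integral elements. We call $B$ \emph{modular of weight $\kappa$} if the following holds. For each $S=\diag(d_1,d_2)$ with $d_1,d_2$ positive integers prime to $\Sig$, there is a tensor $\sum_i\phi_i\otimes h_i\in\omega_{S,\rm f}\otimes\cS_{\kappa-8}$, fixed by $H(\ZZ_p)$ for all $p\notin\Sig$, such that
\begin{equation}
t^{\kappa/2}\,\one_U(S_{x,t})\,B(S_{x,t})=\sum_i\phi_i(x)c_{h_i}(t)\label{tag:51}
\end{equation}
for all $x\in\fC^2$ and $t\in\QQ_{>0}$.
\end{definition}

These functions form a vector space, and the tensor is determined by \eqref{tag:51}. If $\sigma\in\cA_{\kappa-8}$ is unramified outside $\Sig$, then $B_\sigma$ is modular of weight $\kappa$, by \eqref{tag:21} applied to the Fourier--Jacobi coefficients of $\vph_\sigma$.

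The following lemma is in the spirit of the theorems on primitive Fourier coefficients (cf. \cite{Y2}). Put $\hat\fo=\prod_p\fo_p$.

\begin{lemma}\label{lem:51}
Let $B$ be modular of weight $\kappa$. If $B(\diag(1,1,n))=0$ for all positive integers $n$ prime to $\Sig$, then $B=0$.
\end{lemma}

\begin{proof}
For integral $T$, let $e(T)$ be the largest integer prime to $\Sig$ that divides $T^\#$. Suppose that $B\neq0$, and choose $T$ with $B(T)\neq0$ and $e=e(T)$ minimal. We may assume that $T=\diag(d_1,d_2,d_3)$, where $d_1\mid d_2\mid d_3$ are positive integers prime to $\Sig$. Then $e=d_1d_2$, and $e>1$ by hypothesis. Put $S=\diag(d_1,d_2)$.

Assume that the left side of \eqref{tag:51} is nonzero. The last column of $S_{x,t}^\#$ is $e\cdot{}^t(-x_1,-x_2,1)$. Hence $e(S_{x,t})$ divides $e$, and equals $e$ by minimality. It follows that $x$ is integral outside $\Sig$. It is integral at $\Sig$ as well, because $S_{x,t}\in U$.

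For $x\in\fo^2$ we have $u(x)\in M(\ZZ)$, so the left side of \eqref{tag:51} is the same for all such $x$. The tensor attached to $S$ is therefore $\one_{\hat\fo^2}\otimes h$, and $c_h(d_3)\neq0$.

Let $p$ divide $e$. Since $w\in H(\ZZ_p)$ fixes the tensor, the Fourier transform of $\one_{\fo_p^2}$ is a multiple of $\one_{\fo_p^2}$. But its support is the strictly larger lattice $d_1^{-1}\fo_p\oplus d_2^{-1}\fo_p$. This is a contradiction.
\end{proof}

\begin{proposition}\label{prop:51}
The functions $B_\sigma$, with $\sigma\in\cA_{\kappa-8}$ unramified outside $\Sig$, form a basis of the space of modular functions of weight $\kappa$. In particular, this space is zero if $\kappa\leq8$.
\end{proposition}

\begin{proof}
By \eqref{tag:24}, for $n$ prime to $\Sig$ the number $n^{\kappa/2}B_\sigma(\diag(1,1,n))$ is the $n$-th Hecke eigenvalue $a_\sigma(n)$ of the newform of $\sigma$. So the $B_\sigma$ are linearly independent.

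Let $B$ be modular. For $S=1_2$ the left side of \eqref{tag:51} vanishes unless $x\in\fo^2$ and $t$ is an integer prime to $\Sig$. The tensor is thus $\one_{\hat\fo^2}\otimes h$, where
\[h(\tau)=\sum_{n\text{ prime to }\Sig}n^{\kappa/2}B(\diag(1,1,n))\,\bfe(n\tau).\]
For $p\notin\Sig$, the group $H(\ZZ_p)$ fixes $\one_{\hat\fo^2}$, hence also $h$. As $h$ has period $1$, it lies in $S_{\kappa-8}(\Gamma_1(N_0))$ for some $N_0$ whose set of prime factors is $\Sig$.

Decompose $h$ into eigenforms for the Hecke operators prime to $N_0$. This gives $c_h(n)=\sum_jc_ja_{\sigma_j}(n)$ for $n$ prime to $\Sig$, with each $\sigma_j$ unramified outside $\Sig$. Lemma \ref{lem:51} now shows that $B-\sum_jc_jB_{\sigma_j}=0$.
\end{proof}

\begin{proposition}\label{prop:52}
Let $\Pi$ satisfy the Maass relations and be unramified outside $\Sig$. Then $\Pi=\Pi(\sigma)$ for some $\sigma$ unramified outside $\Sig$.
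\end{proposition}

\begin{proof}
Take $\xi$ and $\kappa$ as in Proposition \ref{prop:32}. Take $\xi_{\rm f}$ as in its proof, using a prime of $\Sig$, and fixed by $G(\ZZ_p)$ for $p\notin\Sig$. Then $\vph=\xi\otimes\xi_{\rm f}$ is regular and nonzero, so $\cK_\vph\neq0$. After changing $\xi_{\rm f}$ by Lemma \ref{lem:34} (2), we may assume that
\[\cK_\vph(T)=\one_U(T_\Sig)\,B(T_\infty,T'),\qquad B\neq0.\]
By Proposition \ref{prop:32} (3), $B(Y,\cdot)=0$ for $Y\in-\Omega$.

We claim that $B(Y,\cdot)$ is modular of weight $\kappa$ for each $Y\in\Omega$. The invariance and support conditions hold because $\vph$ is fixed by $P(\ZZ_p)$ for $p\notin\Sig$.

Let $L$ be the identity component of the centralizer of $H$ in $\RR_{>0}M(\RR)$. It acts on $\fJ(\RR)$ through $M(\RR)$. This action respects the block decomposition, preserves both $T_{33}$ and the coordinate $t$ of $T=R_{x,t}$, and is transitive on the positive definite corners $R$.

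For $l\in L$, the vector $l\xi$ still has properties (1) and (2) of Proposition \ref{prop:32}. So for $m\in M(\Af)$, the Fourier--Jacobi coefficients of positive definite index of $\vph(\cdot\,lm)$ are bounded Jacobi forms of weight $\kappa$. Apply \eqref{tag:22} with $S=1_2$ and $t=1$, and let $l$ and $m$ vary. We find that
\begin{equation}
B(R_{x,t},\cdot)=t^{\kappa/2}e^{-2\pi(t+R[x]-1)}B(R\oplus1,\cdot)\qquad(R_{x,t}\in\Omega).\label{tag:52}
\end{equation}

It is thus enough to treat $Y=R\oplus1$. Given $S=\diag(d_1,d_2)$, choose $l\in L$ with $(S\oplus1)[l]=R\oplus1$. Let $\Phi$ be the Fourier--Jacobi coefficient of index $S$ of $\vph(\cdot\,l)$. It is fixed by $H(\ZZ_p)$ for $p\notin\Sig$. By \eqref{tag:52},
\[\Phi_{S_{x,t}}(1)=\vph_{S_{x,t}}(l)=t^{\kappa/2}e^{-2\pi(t+S[x]-1)}\,\one_U(S_{x,t})\,B(R\oplus1,S_{x,t}).\]
Comparison with \eqref{tag:21} gives \eqref{tag:51}. This proves the claim.

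By Proposition \ref{prop:51}, we have $\kappa\geq9$, and each $B(Y,\cdot)$ is a finite linear combination of the countably many $B_\sigma$. The set of $Y\in\Omega$ with $B(Y,\cdot)\neq0$ is open and nonempty. The set of $Y$ for which $B(Y,\cdot)$ lies in a given finite-dimensional space is closed. By Baire's theorem there are a nonempty open set $\Omega'\subset\Omega$ and distinct $\sigma_1,\dots,\sigma_r$ such that
\[0\neq B(Y,\cdot)=\sum_{j=1}^rc_j(Y)B_{\sigma_j}\qquad(Y\in\Omega').\]
The functions $c_j$ are smooth, since $B$ is smooth in $Y$ and the $B_{\sigma_j}$ are linearly independent.

Take a nonzero $\phi\in C_c^\infty(\Omega')$. By \eqref{tag:42}, the two regular forms
\[\phi*\vph\qquad\text{and}\qquad\sum_{j=1}^r(\phi c_j/E_\kappa)*\vph_{\sigma_j}\]
have the same nonzero Kirillov function. They are equal by Lemma \ref{lem:34} (1). So $\Pi$ meets $\bigoplus_j\Pi(\sigma_j)$ nontrivially. The summands are pairwise nonisomorphic, and therefore $\Pi$ is one of them.
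\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:12}]
Theorem \ref{thm:11} gives (1)$\Rightarrow$(2). Theorem \ref{thm:21} (1) and the exactness of the twisted Jacquet functor give (2)$\Rightarrow$(3). Propositions \ref{prop:31} and \ref{prop:52} give (3)$\Rightarrow$(5)$\Rightarrow$(1). Clearly (4) implies (3).

It remains to deduce (4) from (1). Choose $\Sig$ containing $p$ and the primes where $\sigma$ ramifies. The space $E=\bigotimes_{q\in\Sig}(\Pi_q)_{N,\psi_{1_3}}$ is nonzero by Lemma \ref{lem:32}. In \eqref{tag:43}, the functional $\vph\mapsto\cK_{\vph,\Sig}(1_3)$ factors through $E$.

Suppose that $\dim E>1$. Then some $\vph$ has nonzero image in $E$, while $\cK_{\vph,\Sig}$ vanishes on a compact open neighborhood $O$ of $1_3$ in $\fJ^\times(\QQ_\Sig)$. The form $\one_O*\vph$ is nonzero and regular, and its Kirillov function is zero. This contradicts Lemma \ref{lem:34} (1).

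The assertion on unramified primes follows from Theorem \ref{thm:11} and Proposition \ref{prop:52}, with $\Sig$ chosen not to contain $p$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:13}]
The three invariants determine the $M(\ZZ_p)$-class of $T$ for every $p$, and conversely. So the lifts $F_h$ have the stated property.

Now let $F$ have this property, and let $\vph$ be the corresponding adelic form. By strong approximation, each $m\in M(\Af)$ lies in $\gamma M(\hat\ZZ)$ for some $\gamma\in M(\QQ)^+$. Then
\[\vph_T(g_\infty m)=a(T[\gamma])(\det T[\gamma])^{-\kappa/2}W_{T,\infty}(g_\infty),\]
and $T[\gamma]$ is $M(\hat\ZZ)$-equivalent to $T[m]$. By the Iwasawa decomposition, $\vph$ satisfies the Maass relations.

By Theorem \ref{thm:12}, $\vph$ is a sum of holomorphic forms of level one lying in representations $\Pi(\sigma)$, with $\sigma\in\cA_{\kappa-8}$ unramified everywhere. By Theorem \ref{thm:21}, the classical Fourier coefficients of such a form are a constant multiple of
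\[(\det T)^{\kappa/2}\prod_pB_{\sigma,p}(T)=(\det T)^{(\kappa-9)/2}\prod_p\tilde f_{p,T}(\alpha_p).\]
These are the coefficients of $F_h$, where $h$ is the eigenform of $\sigma$.
\end{proof}

\end{document}
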